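\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}

\title{Distortion for area-preserving rotations of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every irrational rotation of the $2$-sphere is distorted in a finitely generated group of area-preserving $C^\infty$ diffeomorphisms, and that this group can be chosen to be simple. More generally, a recurrent Hamiltonian diffeomorphism of a closed symplectic manifold, whose periodic points have measure zero, is distorted in a finitely generated simple group of Hamiltonian diffeomorphisms.
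\end{abstract}

\maketitle

\section*{Introduction}

An element $f$ of infinite order in a group is \emph{distorted} if it lies in a subgroup with a finite generating set $S$ such that the word lengths satisfy $|f^q|_S/q\to0$. Distortion is one of the main tools for deciding which groups can act on a manifold. Polterovich \cite{Pol} showed that the group of Hamiltonian diffeomorphisms of a closed surface of genus at least two has no distorted elements, and used this to restrict the area-preserving actions of higher rank lattices. The work of Franks and Handel \cite{FH} gives the same conclusion for the torus, and for the area-preserving diffeomorphisms of the sphere with at least three periodic points. Among the Hamiltonian diffeomorphisms of closed surfaces, this leaves only those of the sphere with two periodic points. The basic example is an irrational rotation.

If the area form is ignored, rotations are well understood. Answering a question from \cite{FH}, Calegari and Freedman \cite{CF} proved that they are distorted in $\Diff^\infty(S^2)$. Avila \cite{Av} then showed that every recurrent diffeomorphism of the circle of infinite order is distorted, and Militon \cite{Mil} extended this to the identity component of the diffeomorphism group of any closed manifold. All these constructions rely on contracting a fixed open set into smaller and smaller ones, so the groups they produce preserve no volume form. To our knowledge it has remained open whether an irrational rotation is distorted in the area-preserving group, and no distorted element was known in the Hamiltonian group $\Ham(M)$ of any closed symplectic manifold $M$.

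Here we settle this problem: irrational rotations are distorted in $\Ham(S^2)$, as strongly as one wishes. In fact we prove the Hamiltonian version of the theorem of Avila and Militon in every dimension, for maps whose periodic points have measure zero. We do not know whether this last hypothesis can be dropped. We also show that every finitely generated subgroup of $\Ham(M)$ lies in a finitely generated simple one. Infinite finitely generated simple groups are known to act smoothly on the circle \cite{GS} and continuously on the line \cite{HL,MBT}, but we know of no earlier example acting smoothly on a closed manifold and preserving volume. Obstructions to such actions can be found in \cite{FS}.

Our plan resembles the proof by Burillo and Felipe \cite{BF} that the Thompson-like group $F\left(\frac32\right)$ is finitely generated. They pass through a chain of ever more special infinite families of elements. They dispose of the last family by multiplying its members by known elements until their supports lie in a small region, and then showing that everything supported in that region is generated. We do the same, with sets of small volume in the role of the small region. Since supports cannot be shrunk by conjugation, we shrink them by cancellation along a Rokhlin tower. Three ideas are borrowed. Recovering a sequence of commutators from two infinite products is the method of \cite{CF,Av,Mil}. Rearranging small cubes by Hamiltonian maps goes back to Katok \cite{Kat}. The double commutator in the last section is the one used by Higman \cite{Hig} and Epstein \cite{Eps}.

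Section~\ref{back} fixes the notation and states the results. The next three sections each introduce a family of elements, and express the previous family in terms of the new one. Section~\ref{dist} puts the three steps together, and Section~\ref{simp} constructs the simple groups.

\section{Background}\label{back}

Throughout, $(M,\omega)$ is a closed connected symplectic manifold of dimension $d\geq2$, and $\vol$ is the measure that agrees with Lebesgue measure in Darboux charts. Maps are composed from right to left, and $[a,b]=aba^{-1}b^{-1}$. Unless otherwise stated, functions and diffeomorphisms are smooth and carry the $C^\infty$ topology. We say that an object constructed from $H$ \emph{tends to $0$ with $H$} if it lies in any prescribed neighbourhood of $0$ once $H$ is close enough to $0$.

A \emph{Hamiltonian} is a function $H\colon[0,1]\times M\to\RR$. It defines vector fields $X_t$ by $\omega(X_t,\cdot)=-dH_t$, with flow $\varphi_H^t$ and time-one map $\varphi_H$. These time-one maps form the group $\Ham(M)$. A function $F$ on $M$ is regarded as a Hamiltonian independent of time, and in that case $\varphi_F^m=\varphi_{mF}$ is also the $m$-th power of $\varphi_F$. For $g\in\Ham(M)$, the flows $\varphi_H^t\varphi_G^t$, $(\varphi_H^t)^{-1}$ and $g\varphi_H^tg^{-1}$ are generated, respectively, by
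\begin{equation}\label{laws}
H_t+G_t\circ(\varphi_H^t)^{-1},\qquad -H_t\circ\varphi_H^t,\qquad H_t\circ g^{-1}.
\end{equation}
We write
$$\Cal(H)=\int_0^1\!\!\int_M H_t\,d\!\vol\,dt,$$
and we call $H$ \emph{balanced} if $\Cal(H)=0$. A Hamiltonian is \emph{supported in} a set if all the $H_t$ vanish outside one compact subset of it. If $Q$ is an open cube in a Darboux chart or in $\RR^d$, then $\Ham^0(Q)$ is the group of time-one maps of balanced Hamiltonians supported in $Q$, that is, the kernel of the Calabi homomorphism of $Q$.

We need three known results from symplectic geometry.

\begin{fct}[Banyaga \cite{Ban}]\label{banyaga}
The groups $\Ham(M)$ and $\Ham^0(Q)$ are simple and non-abelian.
\end{fct}

\begin{fct}\label{weinstein}
Every $h\in\Ham(M)$ close enough to the identity is the time-one map of a balanced Hamiltonian whose flow fixes all the fixed points of $h$, and which tends to $0$ as $h$ tends to the identity.
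\end{fct}

Indeed, in a Weinstein chart $h$ corresponds to a small closed $1$-form $\sigma$, whose zeros are the fixed points of $h$ and whose class lies in the flux group \cite[Chapter 10]{MS}. The flux group is discrete by Ono's theorem \cite{Ono}, so $\sigma$ is exact, and the forms $t\sigma$ give the required flow. For the sphere, Ono's theorem is not needed.

If $H$ is small and $x$ is a fixed point of $\varphi_H$, the trajectory of $x$ bounds a disc $\Delta$ in a small ball around $x$. The \emph{action} of $x$ is
$$\cA_H(x)=\int_0^1H_t(\varphi_H^t(x))\,dt-\int_\Delta\omega.$$

\begin{fct}\label{action}
If $H$ and $G$ are sufficiently small balanced Hamiltonians with $\varphi_H=\varphi_G$, then $\cA_H(x)=\cA_G(x)$ for every fixed point $x$.
\end{fct}

This is the invariance of the normalized action under homotopies with fixed endpoints, see \cite{Sch} or \cite[Chapter 13]{Polbook}. It applies because linear interpolation in a Weinstein chart joins the two flows through small Hamiltonian flows. The usual normalization asks every $H_t$ to have mean zero, but subtracting the means from a balanced Hamiltonian does not change the action.

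We fix once and for all a number $r>0$ and finitely many Darboux charts, each identified with $(-4r,4r)^d$, whose \emph{central cubes} $(-r,r)^d$ cover $M$. Cubes will always have sides parallel to the axes. Suppose that a closed cube is translated along a segment inside a chart. Cutting off a linear function, we obtain an element of $\Ham(M)$ that agrees with the translation on the cube, and is supported in any given neighbourhood of the region swept out. We call this \emph{sliding} the cube.

A diffeomorphism $f$ is \emph{recurrent} if $f^{q_i}$ tends to the identity for some sequence $q_i\to\infty$. We can now state our results.

\begin{thm}\label{main}
Let $f\in\Ham(M)$ be recurrent, and suppose that its periodic points form a set of measure zero. Then $f$ is distorted in $\Ham(M)$. Moreover, for every increasing function $\Phi\colon\NN\to\NN$ there is a finite set $S\subset\Ham(M)$ containing $f$ such that $q\geq\Phi(|f^q|_S)$ for infinitely many $q$.
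\end{thm}

\begin{thm}\label{simple}
Every finitely generated subgroup of $\Ham(M)$ is contained in an infinite finitely generated simple subgroup of $\Ham(M)$.
\end{thm}

Enlarging $S$ does not increase word lengths, so the set $S$ in Theorem~\ref{main} can be chosen to generate a simple group. The hypotheses of that theorem hold for every element of infinite order in a compact Lie subgroup of $\Ham(M)$: such an element is recurrent by compactness, and its powers are non-trivial isometries of a Riemannian metric, so their fixed sets have measure zero. In particular we have the following.

\begin{crl}
Every irrational rotation of $S^2$ is distorted in a finitely generated simple group of area-preserving $C^\infty$ diffeomorphisms.
\end{crl}

To prove Theorem~\ref{main} we use three families, named \emph{cobwebs}, \emph{swarms} and \emph{hives} after the shape of their supports. Powers of $f$ close to the identity will be written in terms of cobwebs, and cobwebs in terms of commutators supported on swarms. Infinitely many of these commutators will then be housed in finitely many hives. At each step, the length of the expression will be fixed before the power of $f$ is chosen.

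\section{Cobwebs}

The supports in our first family will have very little volume, although they may stretch across the whole manifold.

\begin{dfn}
Let $K\subseteq M$ be compact. A \emph{cobweb on $K$} is a balanced Hamiltonian supported in $K$.
\end{dfn}

\begin{prp}\label{cobwebs}
Suppose that the periodic points of $f\in\Ham(M)$ have measure zero, and let $\varepsilon>0$. There are an integer $N$ and a compact set $K$ with $\vol(K)<\varepsilon$ such that every $h\in\Ham(M)$ which commutes with $f$ and is close enough to the identity can be written as
$$h=\Bigl(\,\prod_{j=0}^{N-1}f^j\varphi_Cf^{-j}\Bigr)\varphi_R,$$
where $C$ and $R$ are cobwebs on $K$ that tend to $0$ as $h$ tends to the identity.
\end{prp}

The product in brackets will agree with $h$ on most of $M$. To recognize what is left over as a cobweb, we use the action.

\begin{lmm}\label{cutoff}
Let $O_1$ and $O$ be open sets with $\overline{O_1}\subseteq O$. Let $Z$ be a sufficiently small balanced Hamiltonian such that $\varphi_Z(x)=x$ and $\cA_Z(x)=0$ for all $x\in O$. Then $\varphi_Z=\varphi_R$ for a cobweb $R$ on $M\setminus O_1$ that tends to $0$ with $Z$.
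\end{lmm}

\begin{proof}
By Fact~\ref{weinstein} we have $\varphi_Z=\varphi_G$, where $G$ is balanced, tends to $0$ with $Z$, and has a flow that fixes $O$ pointwise. Hence, on each component of $O$, the function $G_t$ is a constant $c(t)$. The action $\cA_G$ on this component is $\int_0^1c(t)\,dt$, and this number vanishes by Fact~\ref{action}.

Fix a function $\theta$ supported in $O$ and equal to $1$ on $O_1$, and put $R=(1-\theta)G$. This Hamiltonian vanishes on $O_1$. It is balanced, because the time integral of $\theta G$ is zero at every point. On the invariant set $M\setminus O$, the flows of $R$ and $G$ coincide. On a component of $O$ we have $R_t=c(t)-c(t)\theta$, so there $\varphi_R$ is the flow of $\theta$ at time $-\int_0^1c(t)\,dt=0$. Therefore $\varphi_R=\varphi_G$ everywhere.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cobwebs}]
Choose $N\geq2$ with $\vol(M)/N<\varepsilon/2$. The map $f$ preserves volume and almost no point is periodic. So Rokhlin's lemma gives a measurable set $B_0$ such that $B_0,f(B_0),\dots,f^{N-1}(B_0)$ are disjoint and the complement of their union has volume less than $\varepsilon/2$. By inner regularity we may take $B_0$ compact. Then it has an open neighbourhood $B$ for which the sets $f^j(B)$ are still disjoint. Here and below, $0\leq j<N$. In particular $\vol(B)<\varepsilon/2$.

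Choose open sets $B_1,B_2,B_3$ with
$$B_0\subseteq B_1,\qquad \overline{B_1}\subseteq B_2,\qquad \overline{B_2}\subseteq B_3,\qquad \overline{B_3}\subseteq B,$$
and put $O_1=\bigcup_jf^j(B_1)$ and $O=\bigcup_jf^j(B_2)$. Let $\chi$ be a function supported in $B$ and equal to $1$ on $B_3$. Let $E$ be a function of integral $1$ supported in $B\setminus\overline{B_3}$, a set which is non-empty because $M$ is connected. The compact set
$$K=(M\setminus O_1)\cup\supp\chi\cup\supp E$$
has volume less than $\varepsilon$. None of these choices depends on $h$.

Now write $h=\varphi_H$ as in Fact~\ref{weinstein}, and define
$$C=\chi H-\Cal(\chi H)E,\qquad T=\sum_jC\circ f^{-j},\qquad H^{(j)}=H\circ f^{-j}.$$
All of these are balanced and tend to $0$ with $H$, and $C$ is a cobweb on $K$. The summands of $T$ have disjoint supports, so $\varphi_T=\prod_jf^j\varphi_Cf^{-j}$. Since $h$ commutes with $f$, the time-one map of $H^{(j)}$ is $f^jhf^{-j}=h$.

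Let $Z$ be the Hamiltonian obtained by running $H$ and then running $T$ backwards, with a fixed reparametrization of time that makes it smooth. Define $Z^{(j)}$ in the same way, with $H^{(j)}$ in place of $T$. These Hamiltonians are balanced and tend to $0$ with $H$. We have $\varphi_Z=\varphi_T^{-1}h$, while $\varphi_{Z^{(j)}}$ is the identity. Comparing $Z^{(j)}$ with the zero Hamiltonian in Fact~\ref{action}, we see that $\cA_{Z^{(j)}}$ vanishes everywhere.

Take $x\in f^j(B_2)$. If $H$ is small enough, the trajectory of $x$ under $H^{(j)}$ stays in $f^j(B_3)$, where $H^{(j)}=T$. So $x$ has the same trajectory under $Z$ as under $Z^{(j)}$, and the two Hamiltonians take the same values along it. It follows that $\varphi_Z(x)=x$ and $\cA_Z(x)=0$. This holds for all $x\in O$, and Lemma~\ref{cutoff} gives the required cobweb $R$ with $\varphi_R=\varphi_T^{-1}h$.
\end{proof}

\section{Swarms}

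A set of small volume need not fit inside a small ball by a Hamiltonian map. For example, a thin annulus around the equator of the sphere does not. We therefore break cobwebs into many tiny pieces that can travel separately.

\begin{dfn}
Fix one of the charts, a number $s>0$, and a coset of $4s\ZZ^d$ in $s\ZZ^d$. The corresponding \emph{grid of mesh $s$} consists of the closed cubes of side $3s$ that are contained in $(-2r,2r)^d$ and have their centres in this coset. A \emph{swarm of mesh $s$} is a union of some of the cubes of one grid, possibly of none.
\end{dfn}

The cubes of a grid are pairwise disjoint, and each chart has $4^d$ grids of a given mesh.

\begin{prp}\label{swarms}
There is an integer $\kappa$ with the following property. Let $K$ be a compact set with $\vol(K)<v$, and let $s$ be small enough. Then there are swarms $U_1,\dots,U_\kappa$ of mesh $s$, each of volume less than $v$, such that the chart of $U_j$ depends only on $j$ and the following holds. For every neighbourhood $W$ of $0$ in $C^\infty(M)$ there is an integer $m$ such that every sufficiently small cobweb $H$ on $K$ satisfies
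$$\varphi_H=\prod_{j=1}^\kappa\bigl[\varphi_{F_j}^m,\varphi_{G_j}^m\bigr]$$
for some functions $F_j,G_j\in W$ supported in $U_j$.
\end{prp}

We need two lemmas. The first is Banyaga's fragmentation lemma \cite{Ban}, whose proof we recall in order to keep track of the number and the size of the factors.

\begin{lmm}\label{frag}
Let $K$ be a compact connected set, covered by open sets $Q_1,\dots,Q_p$ that all meet $K$. Every sufficiently small cobweb $H$ on $K$ satisfies $\varphi_H=\varphi_{H_1}\cdots\varphi_{H_p}$, where $H_i$ is a balanced Hamiltonian supported in $Q_i$ that tends to $0$ with $H$.
\end{lmm}

\begin{proof}
Choose functions $\rho_i$ supported in $Q_i$ whose sum is $1$ on $K$. Let $\psi_i^t$ be the flow of $(\rho_1+\dots+\rho_i)H$, with $\psi_0^t$ the identity. By \eqref{laws}, the flow $(\psi_{i-1}^t)^{-1}\psi_i^t$ is generated by $H_i=(\rho_iH)\circ\psi_{i-1}^t$, which is supported in $Q_i$ when $H$ is small. These Hamiltonians have all the required properties except that of being balanced. However, $\sum_i\Cal(H_i)=\Cal(H)=0$.

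Suppose that $i<l$ and that $Q_i$ meets $Q_l$. Fix a function $E$ of integral $1$ supported in $Q_i\cap Q_l$, and let $u$ be the product of the factors strictly between the $i$-th and the $l$-th. For any real number $c$,
$$\varphi_{H_i}\,u\,\varphi_{H_l}=(\varphi_{H_i}\varphi_{cE})\,u\,(\varphi_{-cE\circ u}\,\varphi_{H_l}).$$
As $u$ is close to the identity, $E\circ u$ is supported in $Q_l$. So we can raise $\Cal(H_i)$ by $c$ and lower $\Cal(H_l)$ by $c$ without changing the product. The intersection graph of the sets $Q_i$ is connected, because $K$ is. One such transfer for each edge of a spanning tree, starting from the leaves, makes all the Hamiltonians balanced. The amounts transferred tend to $0$ with $H$.
\end{proof}

The second lemma writes each piece as a bounded product of commutators. A theorem of this kind with smooth dependence is due to Edtmair \cite{Edt}. The version we need follows from Fact~\ref{banyaga} by a category argument.

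\begin{lmm}\label{comm}
There is an integer $k$, depending only on $d$, with the following property. Let $Q\subset Q^+$ be concentric open cubes in $\RR^d$ of sides $2s$ and $3s$. Let $\cF$ be the space of functions supported in $\overline{Q^+}$, and let $W$ be a neighbourhood of $0$ in $\cF$. Then there is an integer $m$ such that, for every sufficiently small balanced Hamiltonian $H$ supported in $\overline Q$, the map $\varphi_H$ is a product of $k$ commutators $[\varphi_F^m,\varphi_G^m]$ with $F,G\in W$.
\end{lmm}

\begin{proof}
Conjugation by $x\mapsto sx+x_0$ turns the flow of $H$ into the flow of $s^2H((x-x_0)/s)$. So it is enough to treat one pair of cubes. We may also assume that $W$ is open.

Let $\cH$ be the space of balanced Hamiltonians supported in $\overline Q$. It is a separable Fr\'echet space, and the first two formulas in \eqref{laws} make it a Polish group. The map $H\mapsto\varphi_H$ is a continuous homomorphism from $\cH$ to $\Ham^0(Q^+)$.

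Let $\cH_l$ be the set of those $H\in\cH$ for which $\varphi_H$ is a product of $l$ commutators $[\varphi_F,\varphi_G]$ with $F,G\in\cF$. The commutators with $F$ and $G$ supported in $Q^+$ generate a non-trivial normal subgroup of $\Ham^0(Q^+)$, which is the whole group by Fact~\ref{banyaga}. Hence the sets $\cH_l$ cover $\cH$, and by Baire's theorem one of them is not meagre. Fix this $l$, which does not depend on $W$, and put $k=2l$.

Let $\cH_{l,m}$ be defined like $\cH_l$, with the additional requirement that $F/m$ and $G/m$ lie in $W$ for all the functions used. These sets cover $\cH_l$, so one of them is not meagre. It is the projection of a Borel subset of $\cH\times\cF^{2l}$, so it is analytic and has the Baire property \cite[Theorem 21.6]{Kec}. Pettis's theorem \cite[Theorem 9.9]{Kec} says that if a subset $A$ of a Polish group is non-meagre and has the Baire property, then $A^{-1}A$ contains a neighbourhood of the identity. We apply it to $A=\cH_{l,m}$. Since $[a,b]^{-1}=[b,a]$ and $\varphi_F=\varphi_{F/m}^m$, the lemma follows.
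\end{proof}

\begin{proof}[Proof of Proposition~\ref{swarms}]
Enlarge $K$ to a finite union of closed balls, still of volume less than $v$, and then join the balls by smooth arcs. In this way we may assume that $K$ is connected. Fix a neighbourhood $K^+$ of $K$ of volume less than $v$.

In each chart, take the open cubes of side $2s$ with centres in $s\ZZ^d$ that contain a point of $K$ lying in the central cube. Together, these cubes cover $K$. If $s$ is small, the concentric closed cubes of side $3s$ lie in $K^+$ and in $(-2r,2r)^d$. Sort the cubes into classes, according to their chart and to the residue of their centre modulo $4s\ZZ^d$. The enlarged cubes of each class then form a swarm of volume less than $v$.

List the cubes class by class and apply Lemma~\ref{frag}. Then apply Lemma~\ref{comm} to each factor. All the cubes are translates of a single one, so we can use the same neighbourhood of $0$, and the same $m$, for all of them. We take this neighbourhood so small that any sum of functions from it, one for each cube of a class, lies in $W$.

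Within one class the enlarged cubes are disjoint. Hence the product of the factors of this class is
$$\prod_Q\prod_{i=1}^k\bigl[\varphi_{F_{Q,i}}^m,\varphi_{G_{Q,i}}^m\bigr]
=\prod_{i=1}^k\Bigl[\varphi_{\sum_QF_{Q,i}}^m,\ \varphi_{\sum_QG_{Q,i}}^m\Bigr].$$
This proves the proposition, with each swarm repeated $k$ times, and with $\kappa$ equal to $4^dk$ times the number of charts.
\end{proof}

\section{Hives}

We now prepare a home for infinitely many swarms. Let $e_1,e_2$ be the first two coordinate vectors. In each chart, and for each $n\geq1$, let $D_n$ be the closed cube of side $4^{-n}r$ centred at $2^{-n}re_1$, and let $D_n'=D_n+re_2$. The projections of the cubes $D_n$ to the first axis are pairwise disjoint. The sets
$$X=\{0\}\cup\bigcup_nD_n,\qquad Y=\{re_2\}\cup\bigcup_nD_n'$$
are compact and disjoint, and each $X\setminus D_n$ is compact. We put $v_n=(4^{-n}r/2)^d$.

\begin{dfn}
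Let $F_1,F_2,\dots$ be functions with $\|F_n\|_{C^n}\leq2^{-n}$. Suppose that, in one fixed chart, either every $F_n$ is supported in $D_n$, or every $F_n$ is supported in $D_n'$. The time-one map of $\sum_nF_n$ is called a \emph{hive}.
\end{dfn}

The series converges in the $C^\infty$ topology, so a hive belongs to $\Ham(M)$. It agrees with $\varphi_{F_n}$ on the $n$-th cube, and is the identity outside the cubes. Hives will be the generators that matter in the next statement.

\begin{prp}\label{hives}
Let $K_1,K_2,\dots$ be compact sets with $\vol(K_n)<v_n$. There are integers $L_n$ and neighbourhoods $V_n$ of the zero Hamiltonian with the following property. For any choice of cobwebs $H_n\in V_n$ on $K_n$, there is a finite set $S\subset\Ham(M)$ such that every $\varphi_{H_n}$ lies in $\langle S\rangle$ and satisfies $|\varphi_{H_n}|_S\leq L_n$.
\end{prp}

First we check that a swarm of small volume fits in $D_n$.

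\begin{lmm}\label{move}
Given $n$, every swarm of volume less than $v_n$ and of sufficiently small mesh can be mapped into the interior of the cube $D_n$ of its chart by an element of $\Ham(M)$.
\end{lmm}

\begin{proof}
Let $\delta=4^{-n}r$ and let $s$ be the mesh. The swarm has at most $v_n/(3s)^d=(\delta/6s)^d$ cubes. The interior of $D_n$ contains at least $(\delta/4s-2)^d$ cubes of the same grid, which is a larger number when $s$ is small.

View the cubes of the grid as the vertices of a rectangular lattice graph, and place a token on each cube of the swarm. A token can be moved to an adjacent empty vertex by sliding its cube, and this does not disturb the other tokens. In a connected graph, such moves take any set of occupied vertices to any other set of the same size. So all the tokens can be brought inside $D_n$.
\end{proof}

The conclusion of Lemma~\ref{move} is an open condition in the $C^0$ topology. The next lemma therefore allows a single finitely generated group to do all the moving.

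\begin{lmm}\label{dense}
There is a finitely generated subgroup $\Gamma$ of $\Ham(M)$ that is dense in the $C^0$ topology.
\end{lmm}

\begin{proof}
In each chart, choose a function $\zeta$ supported in the chart and equal to $1$ on $(-3r,3r)^d$, and a function $\eta$ supported in $(-2r,2r)^d$ and equal to $1$ on the central cube. Consider the functions $\zeta P$, where $P$ is a monomial of degree at most $3$, and the functions $\eta x_i$, where $x_i$ is a coordinate. Let $\Gamma$ be generated by their flows at the times $1$ and $\sqrt2$. Let $\overline\Gamma$ be its $C^0$ closure in $\Ham(M)$, and put
$$\fg=\{F\in C^\infty(M):\varphi_F^t\in\overline\Gamma\text{ for all }t\in\RR\}.$$
The set $\fg$ is closed in $C^\infty(M)$, and it contains the constants and the functions just listed. It is a vector space, because $(\varphi_F^{t/n}\varphi_G^{t/n})^n$ converges uniformly to $\varphi_{F+G}^t$. If $F,G\in\fg$, then $F\circ\varphi_G^t\in\fg$ by \eqref{laws}. Differentiating in $t$, we see that $\fg$ is closed under the Poisson bracket.

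The polynomials of degree at most $3$ generate the Lie algebra of all polynomials. Indeed, the homogeneous polynomials of each degree form an irreducible module over the quadratic ones, and for conjugate coordinates $x,y$ and $e\geq1$ the bracket $\{x^3,y^e\}$ is non-zero of degree $e+1$. Hence every polynomial $P$ agrees on $(-3r,3r)^d$ with an element of $\fg$, and so $\{P,\eta x_i\}\in\fg$. By polynomial approximation, $\{G,\eta x_i\}\in\fg$ for every smooth function $G$.

If $G$ is supported in the central cube, these brackets are its partial derivatives, up to sign. Every function of integral zero supported in the central cube is a sum of such derivatives. In turn, every function of integral zero on $M$ is a sum of functions of integral zero supported in central cubes. Therefore $\fg=C^\infty(M)$. Finally, the maps $\varphi_F$ with $F\in C^\infty(M)$ generate a non-trivial normal subgroup of $\Ham(M)$, so $\overline\Gamma=\Ham(M)$ by Fact~\ref{banyaga}.
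\end{proof}

\begin{proof}[Proof of Proposition~\ref{hives}]
Let $S_0$ be a finite generating set of $\Gamma$. For each $n$, apply Proposition~\ref{swarms} to $K_n$ and $v_n$, with a mesh that is also small enough for Lemma~\ref{move}. We obtain swarms $U_{n,1},\dots,U_{n,\kappa}$. For a given $j$, all the swarms $U_{n,j}$ lie in one chart, and $D_n$, $D_n'$, $X$ and $Y$ will refer to that chart.

By Lemmas~\ref{move} and~\ref{dense}, there is $g_{n,j}\in\Gamma$ that maps $U_{n,j}$ into the interior of $D_n$. We can slide $D_n$ onto $D_n'$ while keeping $X\setminus D_n$ fixed. Approximating this slide, we find $t_{n,j}\in\Gamma$ such that the element $u_{n,j}=t_{n,j}g_{n,j}$ maps $U_{n,j}$ into the interior of $D_n'$, and
\begin{equation}\label{apart}
t_{n,j}(X\setminus D_n)\cap Y=\varnothing.
\end{equation}
Let $W_n$ be a neighbourhood of $0$ in $C^\infty(M)$ such that, for all $F\in W_n$ and all $j$, the functions $F\circ g_{n,j}^{-1}$ and $F\circ u_{n,j}^{-1}$ have $C^n$ norm at most $2^{-n}$. For this $W_n$, Proposition~\ref{swarms} gives an integer $m_n$, and a neighbourhood $V_n$ in which its conclusion holds. Define
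$$L_n=\sum_{j=1}^\kappa\bigl(4m_n+4|t_{n,j}|_{S_0}+2|u_{n,j}|_{S_0}\bigr).$$

Only now do we take the cobwebs $H_n\in V_n$ on $K_n$. We have
$$\varphi_{H_n}=\prod_{j=1}^\kappa\bigl[\varphi_{F_{n,j}}^{m_n},\varphi_{G_{n,j}}^{m_n}\bigr],$$
with $F_{n,j},G_{n,j}\in W_n$ supported in $U_{n,j}$. Let $A_j$ and $B_j$ be the hives given, respectively, by the functions
$$\sum_nF_{n,j}\circ g_{n,j}^{-1}\qquad\text{and}\qquad\sum_nG_{n,j}\circ u_{n,j}^{-1},$$
and let $S=S_0\cup\{A_1,B_1,\dots,A_\kappa,B_\kappa\}$.

Fix $n$ and $j$, and drop them from the notation, except in $D_n$ and $D_n'$. The maps $a=u\varphi_F^mu^{-1}$ and $b=u\varphi_G^mu^{-1}$ are supported in $D_n'$, and
$$tA^mt^{-1}=a\,\tilde a,\qquad B^m=b\,\tilde b,$$
where $\tilde a$ is supported in $t(X\setminus D_n)$ and $\tilde b$ is supported in $Y\setminus D_n'$. By \eqref{apart}, these two sets and $D_n'$ are pairwise disjoint. So $\tilde a$ and $\tilde b$ commute with each other and with $a$ and $b$. It follows that
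$$\bigl[\varphi_F^m,\varphi_G^m\bigr]=u^{-1}[a,b]\,u=u^{-1}\bigl[tA^mt^{-1},B^m\bigr]u.$$
Multiplying these identities over $j$ writes $\varphi_{H_n}$ as a word in $S$ of length at most $L_n$.
\end{proof}

\section{Distortion}\label{dist}

All that remains is to make the choices in the right order.

\begin{proof}[Proof of Theorem~\ref{main}]
The map $f$ has infinite order, since its periodic points have measure zero. For each $n\geq1$, apply Proposition~\ref{cobwebs} with $\varepsilon=v_{2n}$. This gives an integer $N_n$ and a compact set, which we use as both $K_{2n-1}$ and $K_{2n}$. Proposition~\ref{hives}, applied to the sequence $K_1,K_2,\dots$, gives integers $L_i$ and neighbourhoods $V_i$. Put
$$\ell_n=N_n(L_{2n-1}+2N_n)+L_{2n}.$$

As $f$ is recurrent, there are arbitrarily large $q$ for which $f^q$ is as close to the identity as we like, and of course $f^q$ commutes with $f$. So we can choose $q_n\geq\max\{n\ell_n,\Phi(\ell_n)\}$ such that
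$$f^{q_n}=\Bigl(\,\prod_{j=0}^{N_n-1}f^j\varphi_{C_n}f^{-j}\Bigr)\varphi_{R_n},$$
where $C_n\in V_{2n-1}$ and $R_n\in V_{2n}$ are cobwebs on $K_{2n-1}=K_{2n}$. Take the finite set that Proposition~\ref{hives} provides for the sequence $C_1,R_1,C_2,R_2,\dots$, and add $f$ to it to obtain $S$. Then $|f^{q_n}|_S\leq\ell_n$ for all $n$.

This gives $q_n\geq\Phi(|f^{q_n}|_S)$ and $|f^{q_n}|_S/q_n\leq1/n$. The sequence $|f^q|_S$ is subadditive, so $|f^q|_S/q$ converges, and its limit must be $0$.
\end{proof}

\section{Simple groups}\label{simp}

To make a group simple, we would like to write its generators as products of commutators with small support, and add the entries of these commutators to the group. The new generators would then need the same treatment. We avoid this regress by adding each entry only together with an inverted copy of itself.

\begin{proof}[Proof of Theorem~\ref{simple}]
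Cover $M$ by finitely many open cubes $Q$ of side $\delta$, each centred in a central cube, and put $Q'=Q+2\delta e_1$ and $Q''=Q+2\delta e_2$. We take $\delta$ so small that the closure of $Q\cup Q'\cup Q''$ lies in a cube that can be slid off itself. For each $Q$, sliding gives two elements $\sigma,\tau\in\Ham(M)$ such that:
\begin{itemize}
\item $\sigma$ translates $Q$ onto $Q'$ and is the identity on $Q''$;
\item $\tau$ translates $Q$ onto $Q''$ and is the identity on $Q'$.
\end{itemize}
For $a\in\Ham^0(Q)$, let $a'=\sigma a\sigma^{-1}$ and $a''=\tau a\tau^{-1}$ be its copies in $Q'$ and $Q''$.

Let $\Lambda_0$ be generated by the given finitely generated subgroup, the group $\Gamma$ of Lemma~\ref{dense}, and all the elements $\sigma$ and $\tau$. Cutting a flow into short time intervals writes any element of $\Ham(M)$ as a product of time-one maps of small balanced Hamiltonians. So, by Lemma~\ref{frag} with $K=M$, the groups $\Ham^0(Q)$ generate $\Ham(M)$. They are perfect by Fact~\ref{banyaga}. Hence we can write each of the finitely many generators of $\Lambda_0$ as a product of commutators $[a,b]$, where $a$ and $b$ lie in the same group $\Ham^0(Q)$. For each element $c$ that occurs as an entry of one of these commutators, adjoin to $\Lambda_0$ the two elements
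$$c\,(c')^{-1}\qquad\text{and}\qquad c\,(c'')^{-1}.$$
The resulting group $\Lambda$ is finitely generated and $C^0$ dense, hence infinite. We claim that it is simple.

Let $N$ be a non-trivial normal subgroup of $\Lambda$. Its $C^0$ closure in $\Ham(M)$ is normalized by a dense subgroup, so it is normal, and by Fact~\ref{banyaga} it is all of $\Ham(M)$. Therefore, for each $Q$, some $z\in N$ moves $Q\cup Q'\cup Q''$ off itself. If $x,y\in\Lambda$ are supported in this set, then $zx^{-1}z^{-1}$ commutes with both of them, and so
$$[x,y]=\bigl[[x,z],y\bigr]\in N.$$
In particular, each of our commutators
$$[a,b]=\bigl[a\,(a')^{-1},\ b\,(b'')^{-1}\bigr]$$
lies in $N$. This shows that $\Lambda_0\subseteq N$.

The elements $\sigma$ and $\tau$ are now known to lie in $N$. Since $\sigma$ commutes with $c''$ and $\tau$ commutes with $c'$, we have
$$c\,(c')^{-1}=\bigl[c\,(c'')^{-1},\sigma\bigr]\in N,\qquad c\,(c'')^{-1}=\bigl[c\,(c')^{-1},\tau\bigr]\in N.$$
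Thus $N$ contains every generator of $\Lambda$, and $\Lambda$ is simple.
\end{proof}

\end{document}
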